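\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}

\title{The Price of Stability of Undirected Multicast Games is Unbounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a multicast game, each of $n$ players picks a path to a common root in an undirected graph, and the cost of each edge is split equally among its users. The price of stability compares the cheapest Nash equilibrium with the optimal Steiner tree. If every vertex has a player, this ratio is known to be a constant.

Does it stay constant when the graph has Steiner vertices? The best upper bound is $O(\log\log n)$, while the best lower bound has been about $1.862$. We show that the answer is no: there are multicast games in which every Nash equilibrium costs $\Omega(\sqrt{\log\log n})$ times the optimum. Hence the price of stability of these games is $(\log\log n)^{\Theta(1)}$. The construction uses auxiliary players who destabilize all the cheap trees, and whose own cost is charged globally to a much larger number of ordinary players.
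\end{abstract}

\section{Introduction}

A multicast game is the Steiner tree problem with selfish terminals. We are given an undirected graph with edge costs, a root, and $n$ players located at vertices. Each player chooses a path to the root, and the users of an edge pay for it in equal shares. A Nash equilibrium can cost $n$ times as much as the optimal Steiner tree. Anshelevich et al.~\cite{ADK08} therefore asked about the \emph{best} equilibrium; its ratio to the optimum is the \emph{price of stability}. They proved an upper bound of $O(\log n)$, showed it to be tight for directed graphs, and left the undirected case open.

For \emph{broadcast} games, where every vertex has a player, the bound was lowered to $O(\log\log n)$ by Fiat et al.~\cite{FKL06}, to $O(\log\log\log n)$ by Lee and Ligett~\cite{LL13}, and to a constant by Bil\`o, Flammini and Moscardelli~\cite{BFM13}. Freeman, Haney and Panigrahi~\cite{FHP16} extended the constant bound to graphs in which no two Steiner vertices are adjacent.

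What happens with arbitrary Steiner vertices? This question is described in~\cite{FHP16} as the main open problem of the area. Li~\cite{Li09} gave an upper bound of $O(\log n/\log\log n)$, and a recent preprint~\cite{RGR26} improves it to $O(\log\log n)$. The best lower bound for multicast games is about $1.862$, due to Bil\`o et al.~\cite{BCFM13}.

\subsection{Our Results}

We show that no constant upper bound holds.

\begin{theorem}\label{thm:main}
For all large $n$, there is an undirected multicast game with at most $n$ players in which every pure Nash equilibrium costs $\Omega(\sqrt{\log\log n})$ times the optimal Steiner tree.
\end{theorem}

Kawase and Makino~\cite{KM13} proved a lower bound of the same order for equilibria that minimize Rosenthal's potential. Their instances are broadcast games, so by~\cite{BFM13} they also have cheap equilibria. The work in our proof lies in ruling out \emph{all} cheap equilibria.

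\subsubsection{Our Techniques}

We start from a recursive graph in the style of the Imase--Waxman lower bound for online Steiner tree~\cite{IW91}. All terminals lie on one path of cost $1$. There are $J$ levels of players, who come in large \emph{bundles}. Each bundle can travel through the finer levels, or take a slightly shorter private \emph{road}. If all bundles take roads, the tree costs $\Omega(J)$. However, no single player would pay for an empty road, so we need some other mechanism to perform this edge swap.

Our accounting resembles an idea from the work of Gupta and Kumar on online Steiner tree with deletions~\cite{GK14}. They let ``zombie'' vertices, which need not be connected, take part in building the tree. No local argument pays for a zombie, so zombies are charged globally to the real vertices that outnumber them. Our zombies are players located very far from the graph, who can either enter it at prescribed points or bypass it. A zombie costs much more than the whole graph, but one team of zombies serves a huge number of copies of it.

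When a bundle is not on a road, zombies called \emph{sensors} find its path cheap and join it one after another. Each arriving sensor leaves its partner alone on their shared bypass. This pushes the partners, called \emph{lighters}, onto the road, and the road becomes cheap enough for the bundle. After the bundle moves, the sensors lose their discount and leave, and so do the lighters. At every step a zombie pays a harmonic sum, as in the directed example of~\cite{ADK08} and the absorption moves of~\cite{BFM13}.

An equilibrium need not arise from this process, and the team might be stuck in some other configuration. The main danger is that the sensors sit in a copy where the swap is pending, while the lighters enjoy the road of a copy where it is finished. We prevent this by using an error-correcting code to decide, separately in each place, which partner plays which role. Groups of zombies in different places then compete for a constant fraction of their members, and cannot both survive.

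\subsection{Other Related Work}

When players have arbitrary terminal pairs, the harmonic upper bound of~\cite{ADK08} was improved slightly in~\cite{DFKM15,MMM14}, and to $O((\log\log n)^2)$ in~\cite{RGR26}. Trees that are stable under edge swaps are used in~\cite{IW91,GK14} to prove upper bounds on cost. In our setting the swaps lower Rosenthal's potential but raise the cost. Apart from the existence of equilibria and Hoeffding's inequality, our proof is self-contained.

\section{Multicast Games with Zombies: Notation and Definitions}\label{sec:zombies}

Edge costs $c_e$ are positive, and each player picks a simple path to the root $r$. The \emph{load} $n_e$ is the number of players using $e$, and each of them pays $c_e/n_e$. An \emph{equilibrium} is a choice of paths in which no player can pay less by changing its own path. One always exists~\cite{Ros73}. We allow several players at a vertex; moving them to separate leaves, attached by edges of negligible cost, changes nothing. Let $H(k)=\sum_{i=1}^k 1/i$.

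We often describe a deviation by a walk, since shortening it to a path only helps. A deviating player pays at most $c_e/\max(1,n_e)$ for edge $e$. The following fact is standard.

\begin{fact}\label{fact:tree}
In an equilibrium, two paths that meet at a vertex agree from that vertex on.
\end{fact}
\begin{proof}
Suppose the two suffixes differ. The player who pays at least as much for its suffix can switch to the other one. That suffix contains an edge the player was not using, whose share drops, so the player strictly gains.
\end{proof}

Hence the used edges form a tree directed towards $r$.

Consider a graph made of $N$ \emph{copies} that share only the root. The copies contain \emph{real} players, each within distance $1$ of $r$. We add \emph{zombies}, which come in pairs of \emph{partners}. Each pair has a \emph{bond} $\kappa\in(0,1]$. Each zombie has a possibly empty set of \emph{entries}, which are non-root vertices of the copies, and a \emph{reward} in $[-1,1]$ for each entry. Let $P\ge2$ be an upper bound on the total number of zombies plus the number of real players in one copy, and let $R=4P$.

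Zombies are implemented as ordinary players. Each gets a new terminal vertex, joined to each of its entries by an edge of cost $R$ minus the reward. Each pair gets a new \emph{bypass} vertex, joined to $r$ by an edge of cost $2\kappa$ and to both terminals by edges of cost $R-\kappa$. Edges at zombie terminals are called \emph{long}.

\begin{lemma}\label{lem:long}
In an equilibrium, no player traverses a long edge towards a zombie terminal.
\end{lemma}
\begin{proof}
Otherwise, choose such an edge $f$ that is not preceded by another one in the tree. Its users are zombies and real players of one copy, so each pays at least $(R-1)/P\ge3$ for it. A real player can reach $r$ for at most $1$. A zombie using $f$ is alone on its own first edge, by the choice of $f$. So it pays at least $R+2$, whereas its bypass costs at most $R+1$.
\end{proof}

So real players stay in their own copies. A zombie is \emph{out} if it uses its bypass, and then pays $R$ if its partner is out and $R+\kappa$ otherwise. If it uses an entry, it is \emph{in}. Its \emph{price} is then what it pays from the entry to $r$, and its \emph{surplus} is its reward minus its price. In total it pays $R$ minus its surplus. Hence every equilibrium obeys these rules:
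\begin{itemize}
\item[(R1)] A zombie that is in has surplus at least $-\kappa$. If its surplus is negative, its partner is in.
\item[(R2)] A zombie that is in cannot raise its surplus by changing its entry or its path.
\item[(R3)] A zombie that is out cannot get positive surplus by entering. If its partner is in, it cannot get surplus above $-\kappa$.
\end{itemize}

\section{The Lower Bound: The Construction}

\subsection{A Hierarchical Graph}

Let $J$ be a sufficiently large integer, and let $\delta_j=10^{-6(J+1-j)}$ for $0\le j\le J$. The levels are $j=1,\dots,J$, with level $J$ the coarsest. Set
\[
M_1=2^{J^3},\qquad W_j=M_j^{100/\delta_j},\qquad m_j=W_j^{1000},\qquad M_{j+1}=m_j^3 .
\]
When the level $j$ is fixed we drop the subscript, and also write
\begin{gather*}
T=W^{100},\qquad G=W^{200},\qquad S=m/M,\qquad U=W+M,\qquad \eps=1/m,\\
L=\ln W,\qquad E=\ln M,\qquad \rho=1-\delta_j,\qquad \lambda=1-2\delta_{j-1}.
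\end{gather*}
Since $J$ is large, $E$ exceeds any fixed constant, and $\max(L,10/\delta,2^J)\le M\le W^{10^{-8}}$. Moreover, $\rho<\lambda$ and
\begin{equation}\label{eq:param}
\rho L=L-100E,\qquad (1-\lambda)\ln(4m)\le E .
\end{equation}
The second relation lets us drop the factor $\lambda$ from any logarithm below, at an additive loss of $E$.

A \emph{gadget} is a graph with two \emph{poles} and a height function. The height difference of the poles is its \emph{span}. The gadget $\Gamma_0$ is an edge of cost and span $1$. For $j\ge1$, a level-$j$ \emph{site} consists of the following parts:
\begin{itemize}
\item a \textbf{trunk} edge $op$ of cost $T$, and a \textbf{gate} edge $pg$ of cost $G$;
\item a \textbf{child}, which is $\Gamma_{j-1}$ scaled to have span $m$, with poles $g$ and $g'$;
\item a \textbf{spacer} edge $g'v$ of cost $S$;
\item a \textbf{road}, which is a path $p=y_G,y_{G+1},\dots,y_{m+1}=v$ with edges of cost $\rho$.
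\end{itemize}
The gate, child and spacer form the \emph{inside} of the site. The inside and the road both join $v$ to $p$, and are the two \emph{lanes} of the site. ``Down'' means towards $o$.

The gadget $\Gamma_j$ consists of two sites glued at $v$, and its poles are the two vertices $o$. We place a \emph{bundle} of $W$ real players at $v$. Heights increase from one pole to the other. They change by the cost along trunks, gates and spacers, by the scaled heights within a child, and evenly along a road. So the span is $2(T+G+m+S)\le3m$. The next fact follows by induction; for part~(b), note that a road has cost $\rho(m-G+1)$ and height difference $G+m+S$.

\begin{fact}\label{fact:gadget}
In $\Gamma_j$: (a) every simple path between the poles is monotone in height; (b) every edge costs between $1-2\delta_j$ and $1$ times its height difference; (c) the path between the poles that avoids all roads contains all bundles, and its cost is the span.
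\end{fact}

A copy is $\Gamma_J$ scaled to span $1$, with both poles identified with $r$. We set $P=4m_J$ and take $N=5P^2$ copies. When discussing level $j$, we measure costs, rewards and bonds in the units of $\Gamma_j$. They are scaled along with the gadget.

\subsection{The Zombies}

Level $j$ has one team of $m$ pairs, with \emph{indices} $1,\dots,m$, which serves all level-$j$ gadgets in all copies. Their bond is
\[
\kappa=L-50E .
\]
Give each level-$j$ gadget a word in $\{0,1\}^M$, so that any two words differ in between $M/3$ and $2M/3$ positions. Fact~\ref{fact:code} allows this, since $\ln\ln m_J=O(J^2)$ and so there are at most $2^JN\le e^{M_1/40}$ gadgets. Extend the words periodically.

For $h>G$, the $h$th bit of a gadget's word decides which member of pair $h$ is the \emph{sensor} in that gadget. The other member is the \emph{lighter}. The two sites of a gadget use the same assignment. For $h\le G$, the first member is the sensor in all gadgets and is called a \emph{starter}; the second member has no entries. In each site the entries are as follows.
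\begin{itemize}
\item Sensor $h$ may enter at every point of the child at height $h$, where heights are measured from $g$. (Subdivide edges proportionally as needed.) Its reward is
\[
a_h=\frac{G+T}{W+h}+\ln\Big(1+\frac hW\Big)+2 .
\]
\item Lighter $h$ may enter at $y_h$. Its reward is
\[
b_h=\rho H(h-G)+\frac{T}{m+h-G}+2\eps-\kappa .
\]
\end{itemize}
Roughly, $a_h$ is the price of joining the bundle and all earlier sensors on the inside. Similarly, $b_h+\kappa$ is the price of joining the earlier lighters on an otherwise empty road, once all sensors use the trunk.

Rewards and bonds have absolute value at most $m$, and hence at most $1$ after scaling. Levels $1,\dots,j$ have at most $3m_j$ zombies in total, and at most $2^JW_j\le m_j$ real players per copy. So the requirements of Section~\ref{sec:zombies} are met.

\section{The Lower Bound: The Analysis}

Fix an equilibrium. We go from level $J$ down to level $1$, showing that all bundles use roads and all zombies are out. Call level $j$ \emph{clear} if
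\begin{itemize}
\item[(i)] all zombies of levels above $j$ are out, and no player of a level above $j$ uses an edge of a level-$j$ gadget; and
\item[(ii)] every pole of a level-$j$ gadget has a walk to $r$ with $\sum_e c_e/\max(1,n_e)\le\eps$.
\end{itemize}
Level $J$ is trivially clear. Until Section~\ref{sec:final} we fix a clear level $j$. Gadgets, sites and zombies are those of level $j$ unless we say otherwise. By (i), we can ignore the subdivisions made for higher levels.

\subsection{The Structure of Paths}

No gadget edge has load above $4m$, so crossing a gadget from pole to pole costs a player at least $1/4$. By (ii), a player pays at most $\eps$ after reaching a pole. Hence nobody enters a gadget through a pole. The users of a gadget's edges are therefore its bundle, the zombies that enter it, and at most $M$ players of lower levels (real or not), whom we call the \emph{background}.

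The bundle follows a single path, through one of its two sites. That site is \emph{good} if the bundle uses the road, and \emph{bad} if it uses the inside. The other site is \emph{idle}.

\emph{Step $h$} of an inside is the part of the child between heights $h-1$ and $h$. A path crossing it has length at least $\lambda$ there, and a monotone path has length at most $1$. Step $h$ of a road is the edge $y_{h-1}y_h$. The \emph{members} of a lane are the zombies that enter in it, and its \emph{top} is the member of largest index.

By (R2), a zombie's path never visits a second entry of its own with the same reward. So within its child, a sensor either stays below its entry and leaves through $g$, or stays above it and leaves through $g'$. We say that it \emph{descends} or \emph{ascends}. Our first goal is to show that all zombies travel downwards.

\begin{lemma}\label{lem:gate}
No lighter enters an inside through the gate.
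\end{lemma}
\begin{proof}
Otherwise the path from $p$ goes up the inside to $v$. Then nobody traverses the whole road, and the lighter has come down from its entry on this road. Let $t$ be the largest index of a lighter that does so. Its road edges have loads at most $1,2,\dots,t-G$, and it also uses the spacer. Its price is at least $\rho H(t-G)+S/(4m)>b_t+\kappa$, contradicting (R1).
\end{proof}

\begin{lemma}\label{lem:ascend}
No sensor ascends.
\end{lemma}
\begin{proof}
Consider a site with ascending sensors. Its spacer is directed towards $v$. By Lemma~\ref{lem:gate}, the inside edges used by these sensors carry only ascending sensors and background. Let $k$ be the number of ascending starters. Let $i$ be the least index above $G$ of an ascending sensor, with $i=\infty$ if there is none. If $i$ is finite, then by Fact~\ref{fact:sum} sensor $i$ has price at least
\begin{equation}\label{eq:up}
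\lambda\sum_{d=1}^{m-i}\frac1{M+k+d}+\frac{S}{M+k+m-i+1}\ \ge\ \ln\frac{S}{M+k+1}-E .
\end{equation}
If $k=0$, this is at least $\ln m-3E-1$. But $a_i+\kappa\le\ln m-50E+5$, contradicting (R1).

If $k\ge1$, the highest ascending starter has an index $h\in[k,G]$, so its price is at most $a_h+\kappa\le204LG/k$. It crosses steps $G+1,\dots,\min(i,m)$, where its edges have load at most $M+k\le2Mk$. Hence $\min(i,m)\le G+409LMG\le W^{201}$, and so $i\le W^{201}$. Now \eqref{eq:up} is at least $790L$, while $a_i+\kappa\le203L$. This again contradicts (R1).
\end{proof}

\begin{lemma}\label{lem:empty}
An inside that is used neither by the bundle nor by a lighter has no sensors.
\end{lemma}
\begin{proof}
Suppose its top has index $t$. As all sensors descend, the top has price at least
\[
\lambda\sum_{d=1}^t\frac1{M+d}+\frac G{M+t}.
\]
We show that this exceeds $a_t+\kappa$. If $t\le T$, then since $G=T^2$,
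\[
\frac G{M+t}-\frac{G+T}{W+t}=\frac{G(W-M)-T(M+t)}{(M+t)(W+t)}\ge\frac W{16},
\]
while the other terms of $a_t+\kappa$ add up to at most $102L$. If $t>T$, the price is at least $\ln t-2E-1+G/(W+t)$. This is at least $a_t+L-2E-5>a_t+\kappa$.
\end{proof}

\begin{lemma}\label{lem:apex}
No zombie passes through the vertex $v$ of a gadget.
\end{lemma}
\begin{proof}
First suppose that some road is traversed from $p$ to $v$. Then nobody goes down through the inside of that site, so the site has no sensors by Lemmas~\ref{lem:gate} and~\ref{lem:empty}. Hence the players coming from $p$ are background. We claim that this road has no lighters either. If $i$ were the least index of one, a player at $p$ would pay at least $\rho(i-G)/M$ from there on. It could take the trunk for at most $T+\eps$, so $i-G\le2MT$ and $b_i+\kappa\le102L$. But lighter $i$ pays at least $\rho\sum_{d=1}^{m-i+1}1/(M+d)\ge990L$. This proves the claim.

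So the only zombies reaching $v$ are lighters that go up a road used only by lighters. Suppose there are some. Let $i$ be their least index over both sites, and let $D=m-i+1$. The two sites have the same lighter for each index, so at most $D$ zombies reach $v$. Lighter $i$ cannot continue down the other road, where it would meet its own entry. So it continues through a spacer and a child, and its price is at least
\[
\rho H(D)+\frac S{U+D}+\lambda\sum_{d=1}^m\frac1{U+D+d}.
\]
Since $S\ge U(U+1)$, the middle term is at least $U/(D+1)\ge H(U+D)-H(D)$. So the price is at least $\rho H(m)\ge\rho H(i-G)+\rho G/m>b_i+\kappa$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:down}
Every zombie that is in goes down its own lane and then takes the trunk. Only bad sites have sensors, and idle sites have no zombies.
\end{corollary}
\begin{proof}
It remains to exclude lighters in an idle site. Its road carries only lighters, and its trunk only lighters and background. So a top of index $t$ would pay at least $\rho H(t-G)+T/(M+t-G)$. This exceeds $b_t+\kappa$, because $T(m-M)/(4m^2)>2\eps$.
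\end{proof}

\subsection{Competing Lanes}

For a given lane, let $w(h)$ be the reward at index $h$. Let $\pi(h)$ be the number of steps below that index: $\pi(h)=h$ on an inside, and $\pi(h)=h-G$ on a road. Suppose the top has index $t$, and let $k(d)\le d$ be the number of members with index above $t-d$. By Corollary~\ref{cor:down},
\begin{equation}\label{eq:load}
\text{every edge in step $t-d+1$ has load at most $U+k(d)$.}
\end{equation}
So the price of the top is at least $Q$, where
\[
Q=\lambda\sum_{d=1}^{t}\frac1{U+d}+\frac G{U+t}\ \text{ on an inside},\qquad
Q=\rho\sum_{d=1}^{t-G}\frac1{U+d}\ \text{ on a road}.
\]

\begin{fact}\label{fact:partner}
On a road, $Q>b_t$. Hence the partner of the top is in.
\end{fact}
\begin{proof}
We have $Q\ge\rho H(t-G)-\rho H(U)$, and $\rho H(U)\le L-100E+2=\kappa-50E+2$ by \eqref{eq:param}. Now apply (R1).
\end{proof}

Call an inside \emph{tall} if $t\ge G/W$, and a road \emph{tall} if $t\ge G+W^{99}$. In a tall lane few members can be missing near the top, and positions far below the top are much more attractive than those near it.

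\begin{lemma}\label{lem:tall}
In a tall lane:
\begin{itemize}
\item[(a)] $X:=\sum_{d=1}^{W^{98}}\Big(\frac1{U+k(d)}-\frac1{U+d}\Big)\le2L$.
\item[(b)] Every member with index above $t-W^{10}$ has surplus at most $10L$.
\item[(c)] If $h\le t-W^{14}$ and $\pi(h)\ge W^{98}$, the zombie that can enter this lane at index $h$ can get surplus at least $11L$ there.
\end{itemize}
\end{lemma}
\begin{proof}
On a tall inside, both $T/(W+t)$ and $G/(W+t)-G/(U+t)$ are at most $1$, so $Q\ge a_t-E-5$. With Fact~\ref{fact:partner}, we get $Q\ge w(t)-L/10$ on either kind of lane. By \eqref{eq:load} the top pays at least $Q+\rho X$, and by (R1) it pays at most $w(t)+L$. This gives (a).

A member of index $t-d$ with $d<W^{10}$ pays at least $Q-\sum_{i=1}^d1/(U+i)\ge Q-9L-1$. Its reward is at most $w(t)+1$. This gives (b).

For (c), let $d=t-h$. Before its path first reaches an entry of index $h$, the top pays at least $\rho\sum_{i=1}^d1/(U+i)\ge\ln d-1.1L$. Entering there and following the top therefore has price at most $w(t)-\ln d+2.1L$. Also $w(t)-w(h)\le\ln(1+d/\pi(h))$. So the surplus is at least
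\[
\ln\frac d{1+d/\pi(h)}-2.1L\ \ge\ \ln\frac{\min(d,\pi(h))}2-2.1L\ \ge\ 11L .\qedhere
\]
\end{proof}

\begin{lemma}[Competition]\label{lem:compete}
There are no two tall lanes in different gadgets, with top indices $t_1\ge t_2$, such that both are insides or the second is a road.
\end{lemma}
\begin{proof}
Suppose there are. Both lanes have entries at all indices in $(t_2-W^{98},t_2]$, and $\pi\ge W^{98}$ there in both. Call such an index \emph{common} if its entries in the two lanes belong to the same zombie. For lanes of the same kind, this holds where the two words agree. For lanes of different kinds, it holds where they differ. So any $M$ consecutive indices in this range include at least $M/3$ common ones.

Some member of the second lane has a common index above $t_2-W^{10}$. Otherwise $U+k_2(d)\le0.7d$ for $W^2<d\le W^{10}$, and then $X_2\ge\frac37(8L-1)>2L$. This member has surplus at most $10L$. By (R2) and Lemma~\ref{lem:tall}(c), its index exceeds $t_1-W^{14}$. Hence $t_1-t_2<W^{14}$.

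A common index contributes a member to at most one of the lanes. So for $W^{15}<d\le W^{98}$,
\[
2U+k_1(d)+k_2(d)\le2U+W^{14}+\tfrac53d+M\le1.7d .
\]
Using $1/x+1/y\ge4/(x+y)$, we get $X_1+X_2\ge(4/1.7-2)(83L-1)>4L$. This contradicts Lemma~\ref{lem:tall}(a).
\end{proof}

\subsection{The Key Invariant}

We can now show that the team never splits up.

\begin{lemma}[Invariant]\label{lem:invariant}
If any zombies are in, they are all in the same site, and this site is bad.
\end{lemma}
\begin{proof}
Suppose two insides have sensors, with top indices $t_1\ge t_2$. Both sites are bad, so they belong to different gadgets. By Lemma~\ref{lem:compete} we have $t_2<G/W$, so all members of the second inside are starters. Any of them could enter on the path of the first top. Hence in both sites the share of the gate is at most
\[
a_{t_1}+\kappa\le\frac{G+T}{W+t_1}+1002L .
\]
Let $k$ be the smaller of the two numbers of members. No index occurs in both insides, so $k\le t_1/2$, and also $k<G/W$. One of the gates has share at least $G/(U+k)$, which is at least $W/2$ and so exceeds $1002L$ by a factor of more than $100$. It follows that $W+t_1\le1.02\,(U+t_1/2)$, and hence $t_1\le W$.

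So all these sensors are starters with index at most $W$. Compare what is paid from $g$ to $r$ in the two sites, and take a sensor from a site where this amount is no smaller than in the other. Let it enter the other site on the bundle's path. It pays at most $1$ in the child, and it lowers the share of that gate by at least $G/(4W)^2>1$. This contradicts (R2). Thus at most one site has sensors.

Now suppose a site has lighters but no sensors, and let $t$ be the index of its top. The trunk's share is at least $T/(U+t-G)$ and at most $b_t+\kappa\le1002L$. So the road is tall. By Fact~\ref{fact:partner}, the partner of the top is in. It is in a different gadget, since in this gadget it is a sensor and the other site is idle. Its lane has top index at least $t$, and so is tall. This contradicts Lemma~\ref{lem:compete}.
\end{proof}

\subsection{Performing the Swap}

A child has many paths, and the sensors could be spread over them. We show that they stay close to the bundle.

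\begin{lemma}\label{lem:follow}
In a bad site, every sensor of index $h>W$ has joined the bundle's path by the time it first reaches height $h-W$.
\end{lemma}
\begin{proof}
Let $h$ be the largest index for which this fails, and let $t$ be the top index. Up to height $m/M\ge G$ the child is a single path, so $t\ge h>G$. Define
\[
I(x)=\lambda\sum_{i=1}^x\frac1{U+t-i+1}.
\]
By \eqref{eq:load}, the $i$th term is a lower bound on what a player pays to cross step $i$. Since $t>G$, we have $a_t\le I(t)+E+5$. The top pays at least $I(t)-I(h)$ before it first reaches height $h$. So sensor $h$ could enter on the top's path for a price of at most
\[
a_t+\kappa-I(t)+I(h)\le I(h)+L-49E+5 .
\]
Now consider the actual path of sensor $h$ until it first reaches height $h-W$. The bundle uses none of these edges. Neither does a sensor of larger index, since by Fact~\ref{fact:tree} it would also violate the lemma. So the price of sensor $h$ is at least
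\[
\lambda\sum_{d=1}^W\frac1{M+d}+I(h-W)\ge I(h)+L-2E-2 ,
\]
contradicting (R2).
\end{proof}

\begin{lemma}\label{lem:swap}
No site is bad, and all zombies are out.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:invariant}, it suffices to prove the first claim. Suppose there is a bad site, and choose one that contains all the zombies that are in. Every zombie is then either out or playing its assigned role in this site.

We show by induction on $h$ that sensor $h$ is in. Suppose it is out, and let it enter on the bundle's path, which is monotone in the child. By Lemma~\ref{lem:follow}, step $h-d+1$ of this path is used by the bundle and by all sensors with indices from $h-d+1+W$ to $h-1$. Counting the newcomer, its load is at least $\max(W,d)$. The gate and the trunk get load at least $W+h$. So the price is at most
\[
\sum_{d=1}^h\frac1{\max(W,d)}+\frac{G+T}{W+h}+\eps<a_h ,
\]
contradicting (R3). Hence all $m$ sensors are in.

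Next we show by induction on $h>G$ that lighter $h$ is in. If it were out, it could enter for a price of at most
\[
\rho H(h-G)+\frac T{m+h-G}+\eps<b_h+\kappa .
\]
Its partner is in, so this contradicts (R3). Hence all lighters are in.

A player of the bundle can now get from $v$ to $p$ along the road for at most $H(m)\le1001L$. It currently pays at least $S/U>1001L$ for the spacer alone. So we are not at an equilibrium.
\end{proof}

\subsection{The Final Accounting}\label{sec:final}

\begin{lemma}\label{lem:clear}
If level $j>1$ is clear, then so is level $j-1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:swap}, the level-$j$ zombies are out, and the level-$j$ bundles avoid all children. This gives (i).

For (ii), we work in the units of level $j$. From a pole $g$ of a child, take the gate, the trunk, and the walk from $o$. The sum in (ii) is at most $G+T+\eps$. From $g'$, take the spacer, the bundle's road and trunk, and the walk from the pole reached. The sum is at most $S+(m+T)/W+\eps$. Both are at most $3S=3m_j/M_j$. A length of $m_j$ is at most $3m_{j-1}$ in the units of level $j-1$. In those units the sums are therefore at most $9m_{j-1}/M_j\le1/m_{j-1}$.
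\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:swap} and~\ref{lem:clear}, in every equilibrium every bundle uses one of its two roads. This road costs at least a third of the span of its gadget. The two children of a level-$j$ gadget account for at least a $1-2/M_j$ fraction of its span. So within a copy, the gadgets of each level have total span at least $1/2$. The roads are edge-disjoint, and hence every equilibrium costs at least $NJ/6$.

On the other hand, Fact~\ref{fact:gadget}(c) connects the real players of a copy at cost $1$. Sending all zombies through their bypasses costs at most $P(R+1)\le5P^2=N$, which is one more unit per copy. So the optimum is at most $2N$, and the price of stability is at least $J/12$.

The game has at most $NP+P\le6P^3$ players. Since $\ln M_{j+1}=(3\cdot10^5/\delta_j)\ln M_j$, we have $\ln\ln(6P^3)=O(J^2)$. Given $n$, we can therefore take $J=\Omega(\sqrt{\log\log n})$.
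\end{proof}

\subsection{Elementary Facts}

We used two standard estimates. The second is the Gilbert--Varshamov argument.

\begin{fact}\label{fact:sum}
For integers $x,D\ge0$ and real $s\ge0$,
\[
\sum_{d=1}^D\frac1{x+d}+\frac s{x+D+1}\ge\ln\frac{x+D+1+s}{x+1}.
\]
If $x\ge1$, then also $\sum_{d=1}^D1/(x+d)\le\ln(1+D/x)$.
\end{fact}
\begin{proof}
Compare the sum with an integral, and use $z\ge\ln(1+z)$ for $z=s/(x+D+1)$.
\end{proof}

\begin{fact}\label{fact:code}
If $K\le e^{M/40}$, there are $K$ words in $\{0,1\}^M$ whose pairwise Hamming distances all lie in $[M/3,2M/3]$.
\end{fact}
\begin{proof}
Choose the words independently and uniformly. By Hoeffding's inequality, a given pair fails with probability at most $2e^{-M/18}$. So some pair fails with probability at most $K^2e^{-M/18}<1$.
\end{proof}

\section{Discussion}

The price of stability of undirected multicast games now lies between $\Omega(\sqrt{\log\log n})$ and the $O(\log\log n)$ bound of~\cite{RGR26}, and we have not determined the exponent. Our square root comes from requiring $\delta_{j-1}$ to be much smaller than $\delta_j$, so that all paths through a child look alike to the sensors. Rewards that adapt to the path might avoid this loss. It would also be interesting to know whether the lower bound holds in planar graphs, since our zombies rely on having edges into every copy.

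\end{document}
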